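# Stationary Fronts and Coarsening for Balanced Reaction-Diffusion Equations Forced by Translation Invariant Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study bistable reaction-diffusion equations on $\mathbb R$ whose stable states are exchanged by a symmetry. The forcing is multiplicative, white in time and translation invariant, and its strength is small but fixed. The noise can split a front into several layers, and neither state has a speed advantage that would repair the damage. We prove that the front nevertheless has a unique stationary law, which attracts all front-like data, and that its position obeys an invariance principle. The stationary law is exponentially concentrated near the deterministic front, yet the probability that its width exceeds $w$ is $w^{-1+o(1)}$. In addition, collections of fronts rescale to annihilating Brownian motions, and the two states cannot coexist. The proof is an induction over scales, based on a stability estimate whose constants grow only polynomially in time.

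## 1 Introduction

This paper concerns the limit $t\to\infty$, at a fixed noise strength $\sigma>0$, for equations of the form
$$dU=\big[\partial_{xx}U+f(U)+\sigma^2h(U)\big]dt+\sigma g(U)\,dW^Q_t,\qquad x\in\mathbb R.\tag{1.1}$$
Here $f$ is bistable, $g$ vanishes at the stable states and $W^Q$ has spatial covariance $q(x-y)$.

Hamster and Hupkes [13] computed the stochastic corrections to the waves of such equations. They could define the limiting wave only formally, because their phase tracking breaks down at a finite random time, and they suggested that an invariant measure might lie behind it. We construct this measure in the balanced case, where the deterministic front stands still, and we show that it has features that no expansion in $\sigma$ detects.

**Example: The Nagumo equation.** Our results cover the first example of [13] at its critical parameter value, namely
$$f(u)=u(1-u)(u-\tfrac12),\qquad g(u)=u(1-u),\qquad q(x)=\tfrac12e^{-\pi x^2/4}.$$
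The choice $h=0$ gives the Itô interpretation, while $h=\frac12q(0)gg'$ gives the Stratonovich interpretation.

**Splitting.** The following heuristic explains the difficulty. At a small but positive rate, the noise turns one transition layer into three. If the front were moving, one of the two new gaps would close ballistically. In the balanced case the layers merely diffuse, each of them can split again, and the mixed region could conceivably grow forever.

Three Brownian motions reach distance $w$ without colliding with probability of order $w^{-3}$, and this takes a time of order $w^2$. One therefore expects the front to survive, with a width that exceeds $w$ during a fraction $1/w$ of the time. We prove this prediction.

**Previous results.** The stability theory for (1.1) covers long but finite times. The bounds in [13] hold up to times of order $\sigma^{-2}$. They were extended to exponentially long times in [14], and [3] justifies the expansions conditionally on the wave remaining intact. Brownian motion of a front has been derived in the limit of vanishing noise, for additive forcing in [4, 10, 23] and for Wright–Fisher forcing in [7]. The motion of several well-separated layers is treated in [20], and a description by annihilating Brownian motions was proposed in [8].

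Results for all time at fixed noise are available in two other settings. Tribe and Woodward [22] use a single Brownian motion that does not depend on $x$, so that a monotone front cannot split. For Wright–Fisher noise, Mueller and Tribe [19] construct a stationary interface without a reaction term, and [18] obtains a front speed with one. These two works exploit the square-root form of the noise.

The splitting mechanism is familiar from lattice models. Cox and Durrett [6] proved tightness of the interface for the linear voter model, and its heavy tail was found in [2]. Cardy and Täuber [5] predicted that weak parity-preserving branching is irrelevant in one dimension; see [1] for a Langevin formulation and [21] for the corresponding question about nonlinear voter models. Equation (1.1) has no known dual process and is not a perturbation of a solvable model. We know of no earlier result on its balanced fronts that is valid for all time.

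**Polynomial stability.** Our main tool replaces the Gronwall factor $e^{KT}$ by a power of $T$. A small error can be dominated by a small push in favour of one state, and by Girsanov's theorem such a push hardly changes the law of the solution. This combines the sub- and supersolutions of Fife and McLeod [9] with the idea of sprinkling from percolation theory. It holds whatever the solution looks like, and so allows us to restart, glue and decouple fronts.

**Induction over scales.** If a front is thin on the diffusive scale, then layers behave like annihilating Brownian motions on that scale. The three-path exponent, which also underlies [5, 6], then makes the front thinner still on larger scales. We organise this as a state-dependent drift condition in the sense of Meyn and Tweedie [17].

**Outlook.** We use the comparison principle and the symmetry between the states throughout. Systems, unbalanced nonlinearities and large $\sigma$ are not treated here.

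**Organization.** We state our results in §2 and collect basic facts in §3. The stability estimate is proved in §4, the diffusive limit in §5 and the induction in §6. The stationary law is analysed in §7. Appendix A contains the small-noise estimates that start the induction.

## 2 Main results

### 2.1 Setup

We write $W^Q=p*W$, where $W$ is a cylindrical Wiener process on $L^2(\mathbb R)$, and impose the following conditions.

- **(Hq)** We have $q=p*p$ for an even function $p\in C^1(\mathbb R)$ with $p\ge0$ and $\int p=1$. Both $p$ and $p'$ decay exponentially.
- **(HDt)** The functions $f,h\in C^2([0,1])$ vanish at $0$ and $1$ and change sign under $u\mapsto1-u$. In addition, $f<0$ on $(0,\frac12)$ and $f'(0)<0<f'(\frac12)$.
- **(HSt)** The function $g\in C^2([0,1])$ vanishes at $0$ and $1$, is positive in between, and satisfies $g(1-u)=g(u)$.

Let $\mathcal U$ be the set of measurable functions $\mathbb R\to[0,1]$, let $\|\cdot\|$ be the norm of $L^2(\mathbb R)$, and put $H_a=\mathbf 1_{(-\infty,a]}$. Let $\Phi$ be the decreasing solution of $\Phi''+f(\Phi)=0$ that connects $1$ to $0$ and has $\Phi(0)=\frac12$. We write
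$$\operatorname{dist}(u)=\inf_{y}\|u-\Phi(\cdot-y)\|,\qquad D_0=\|\Phi'\|^{-4}\,\big\|p*(g(\Phi)\Phi')\big\|^2 .$$

For a small $\lambda>0$, fixed in §3.1, we define the edges and the position of $u\in\mathcal U$ by
$$R(u)=\tfrac1\lambda\log\Big(\lambda\!\int e^{\lambda x}u\Big),\quad L(u)=-\tfrac1\lambda\log\Big(\lambda\!\int e^{-\lambda x}(1-u)\Big),\quad \Gamma(u)=\int(u-H_0).$$
All three equal $a$ at $u=H_a$. We call $u$ *front-like* if both edges are finite, and we call $\omega(u)=R(u)-L(u)$ its *width*. Since $(e^{\lambda x}-e^{\lambda\Gamma})(u-H_\Gamma)\ge0$, and similarly for $L$, we have
$$L\le\Gamma\le R,\qquad \int_{R+y}^\infty u\le\lambda^{-1}e^{-\lambda y},\qquad\int_{-\infty}^{L-y}(1-u)\le\lambda^{-1}e^{-\lambda y}.\tag{2.1}$$
In particular, $\operatorname{dist}(u)^2\le K(1+\omega(u))$.

We say that $u$ is *$s$-pure* on a bounded interval $I$, for $s\in\{0,1\}$, if $\int_I|u-s|^2<\exp(-|I|^{1/2})$. It is *pure* on $I$ if this holds for one of the two values of $s$. Purity is inherited by subintervals.

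### 2.2 Statements

Assume (Hq), (HDt) and (HSt). There are constants $\sigma_0,\eta,c,K>0$ such that the following results hold for every $0<\sigma\le\sigma_0$.

**Theorem 2.1 (stationary front).** *There is a probability measure $\pi_\sigma$ on the front-like profiles with $\Gamma=0$ that has the following properties.*

1. *For every front-like $u_0$, the profile $U_t(\cdot+\Gamma(U_t))$ converges in law to $\pi_\sigma$ as $t\to\infty$, for the $L^1$ distance. Moreover, $\pi_\sigma$ is the unique invariant law of this recentred process on front-like profiles.*
2. *For every front-like $u_0$, the process $t\mapsto T^{-1/2}\Gamma(U_{tT})$ converges in law as $T\to\infty$ to a Brownian motion with variance $D_\sigma>0$ per unit time. We have $D_\sigma=\sigma^2(D_0+o(1))$ as $\sigma\to0$.*
3. *We have $\pi_\sigma(\operatorname{dist}>\eta)\le e^{-c/\sigma^2}$ and $\int\min(\operatorname{dist},1)^2\,d\pi_\sigma\le K\sigma^2$.*
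4. *For every front-like $u_0$ and $0<\alpha<1$ we have $\sup_tE\,\omega(U_t)^\alpha<\infty$. As $w\to\infty$,*
$$\pi_\sigma(\omega>w)=w^{-1+o(1)},\qquad\pi_\sigma(\operatorname{dist}^2>w)=w^{-1+o(1)}.$$

A *step function* is a function $\phi:\mathbb R\to\{0,1\}$ with finitely many jumps. If these jumps move as independent Brownian motions and disappear in pairs when they meet, we obtain step functions $\phi_t$. We refer to this process as the *annihilating system*.

**Theorem 2.2 (scaling limit).** *Let $\phi$ be a step function and take $u_0=\phi(\cdot/\sqrt T)$. As $T\to\infty$, the process $t\mapsto U_{tT}(\sqrt T\,\cdot)$ converges in law, in $C([0,\infty);\phi+L^2)$, to the annihilating system with variance $D_\sigma$.*

**Theorem 2.3 (coarsening).** *For every $\varepsilon>0$ there is $\alpha>0$ such that, for all large $t$ and all $u_0\in\mathcal U$, the profile $U_t$ is pure on $[-\alpha\sqrt t,\alpha\sqrt t]$ with probability at least $1-\varepsilon$. Hence every invariant law of (1.1) on $\mathcal U$ is concentrated on the constants $0$ and $1$.*

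Item (1) gives a meaning to the limiting profile sought in [13], as the mean of $\pi_\sigma$. Item (2) shows that the diffusion constant computed there remains correct to leading order as $t\to\infty$. On the other hand, by (1) and (4) the moment $E\operatorname{dist}(U_t)^r$ stays bounded for $r<2$ and tends to infinity for $r>2$. No choice of phase can remove this divergence.

### 2.3 Overview

**Step 1: Restarting.** Up to a logarithmic error, the right edge of any solution stays behind that of a solution started from a step. The edge is therefore almost subadditive in time.

**Step 2: Layers.** If the expected width at time $T$ is much smaller than $\sigma\sqrt T$, then single fronts are approximately Brownian. Gluing shows that finitely many fronts follow the annihilating system.

**Step 3: Arbitrary data.** Pure intervals can be nucleated with a very small probability. Repeated trials on increasing scales raise this probability to a constant, and trials on decreasing scales raise it almost to one. An arbitrary profile is thus quickly squeezed between two nearby step functions.

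**Step 4: Closing the induction.** A mixed region now collapses to one layer unless three Brownian paths avoid each other. This contracts a moment of the width of order larger than two, which gives the hypothesis of Step 2 at the next scale.

## 3 Preliminaries

From now on $\sigma$ is small. The letters $K$ and $c$ denote positive constants that may change from line to line and do not depend on $\sigma$, unless we say otherwise. For a real random variable, $\|\cdot\|_k$ is its $L^k(P)$ norm.

### 3.1 Basic properties

Extend $f,g,h$ to compactly supported $C^2$ functions with the same symmetries, and put $F=f+\sigma^2h$. The standard theory for Lipschitz coefficients in weighted spaces applies; see [15, 16]. Each $u_0\in\mathcal U$ generates a unique solution, which is a Markov process in $\mathcal U$. One may add a drift $k(t,x)g(U)$ with $k$ bounded. For a given noise, the solution is nondecreasing in both $u_0$ and $k$.

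The dynamics is invariant in law under translations and reflections. Moreover, $1-U$ solves (1.1) driven by $-W$; we call this the *flip*. Statements about $R$ and the state $0$ thus have counterparts for $L$ and the state $1$, which we use without comment. Taking expectations in the mild formulation for ordered solutions gives
$$E|U_t-U_t'|\le e^{Kt}e^{t\partial_{xx}}|u_0-u_0'|.\tag{3.1}$$

Fix $0<\beta\le\min(1,|f'(0)|/8)$. Since $g>0$ on $(0,1)$, we have $F'\le-4\beta+Kg$ on $[0,1]$. Hence
$$F(v+z)-F(v)\le-4\beta z+Kg(v)\min(z,1)+Kz^2,\qquad v\in[0,1],\ z\ge0.\tag{3.2}$$

We write $V^a$ for the solution started from $H_a$, and $V=V^0$. Let $L_1$ be the left edge defined with $\lambda=1$. There is $K_1$ such that $\exp(-L_1(V_t)-K_1t)$ is a supermartingale. We fix $\lambda\le\frac12$ with $\lambda^2\le\beta$ and $\lambda K_1\le2\beta$.

The drift and diffusion coefficients of $\int e^{\lambda x}U_t$ are bounded by multiples of this integral. Thus $R(U_t)$ is an Itô process with bounded coefficients. Its oscillation on a unit time interval has Gaussian tails, and
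$$\Big\|\sup_{t\le T}|R(U_t)-R(u_0)|\Big\|_k\le K_kT,\qquad T\ge1.\tag{3.3}$$
Finally, $u\mapsto1-u(-\cdot)$ preserves the law of $V$, so that
$$ER(V_t)=-EL(V_t)=\tfrac12E\omega(V_t)\ge0.\tag{3.4}$$

### 3.2 Small-noise input

The next three results are proved in Appendix A. We put
$$t_0=\sigma^{-2.1},\qquad \ell(t)=\sigma\sqrt t,$$
and note that $\ell(t)\ge t^{1/42}$ for $t\ge t_0$. We call $u\in\mathcal U$ *centred* if $\|u-\Phi\|=\operatorname{dist}(u)\le\eta$.

**Proposition 3.1.** *There are $t_1,\eta,c_0>0$ with the following property. For each centred initial value $u$ there is an event of probability at least $1-e^{-c_0/\sigma^2}$, called a regular step, on which $u^+=U_{t_1}(\cdot+\vartheta)$ is centred for a unique $\vartheta$. We have*
$$\|\operatorname{dist}(U_{t_1})\|_8\le\tfrac12\|u-\Phi\|+K\sigma .\tag{3.5}$$
*Two centred initial values $u,\hat u$ driven by the same noise satisfy*
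$$E\big[\|u^+-\hat u^+\|+|\vartheta-\hat\vartheta|\,;\ \text{both steps regular}\big]\le\tfrac12\|u-\hat u\|.\tag{3.6}$$

**Proposition 3.2.** *We have $E\omega(V_t)\le K$ for $t\le e^{c_0/(3\sigma^2)}$. For each fixed $n$ there is a Brownian motion $B$ with variance $\sigma^2D_0$ such that $\|\sup_{t\le nt_0}|R(V_t)-B_t|\|_4\le K_n\log(1/\sigma)$.*

**Proposition 3.3.** *Fix $\gamma>0$. For small $\sigma$, each of the following has probability at least $e^{-\gamma/\sigma^2}$.*

1. *For any $u_0\in\mathcal U$: the solution is pure on $[-\sigma^{-0.08},\sigma^{-0.08}]$ at time $\sigma^{-0.8}$.*
2. *For any $u_0$ with $\omega(u_0)\le\sigma^{-0.06}$: we have $\operatorname{dist}(U_{1/\sigma})\le\eta$.*

## 4 Polynomial stability

Throughout this section $T\ge1/\sigma$, so $T$ is large. Let $\mathcal A_T$ be the set of $u\in\mathcal U$ for which there are $s_\pm\in\{0,1\}$ with $\int_{\pm x>0}e^{\lambda|x|}|u-s_\pm|\le e^T$. It contains all step functions with jumps in $[-T,T]$ and all front-like profiles with edges in $[-T,T]$.

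Let $U$ start from $u_0\in\mathcal A_T$. An *approximate solution* is an adapted process $Y$ with $Y_0$ deterministic and $Y-U\in C([0,T];L^2)\cap L^2(0,T;H^1)$, which satisfies
$$dY=[\partial_{xx}Y+F(Y)+e]\,dt+\sigma g(Y)\,dW^Q+B\,d\mathcal W .$$
Here $\mathcal W$ is a cylindrical Wiener process that has $W$ as a component. The *defect* of $Y$ is
$$\mathcal E_t=\|Y_0-u_0\|^2+\int_0^t\big(\|e\|^2+\|B\|_{HS}^2\big)ds .$$

**Proposition 4.1.** *Let $e^{-\sqrt T}\le\varepsilon\le T^{-80}$. With probability at least $1-\varepsilon^{1/20}$, we have $\|Y_t-U_t\|\le\varepsilon^{1/20}$ for all $t\le T$ with $\mathcal E_t\le\varepsilon$.*

### 4.1 The tilted solution

Put $\delta=\varepsilon^{1/4}$ and $\chi=p*\mathbf 1_{[-2T^2,2T^2]}$, so that $0\le\chi\le1$ and $\chi\ge\frac12$ on $[-T^2,T^2]$. The *tilted solution* $\tilde U$ starts from $u_0$ and has the additional drift $\delta\chi g(\tilde U)$. Then $\tilde U\ge U$.

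The process $\tilde U$ solves (1.1) driven by $W+\delta\sigma^{-1}t\,\mathbf 1_{[-2T^2,2T^2]}$. The Girsanov density of this shift on $[0,T]$ has variance $\exp(4\delta^2\sigma^{-2}T^3)-1\le\delta^2T^6$. Any real functional $\Psi$ of the path therefore satisfies
$$|E\Psi(\tilde U)-E\Psi(U)|\le\delta T^3\|\Psi(U)\|_2.\tag{4.1}$$
Comparing with the constant solutions as in (3.1), we find for $t\le T$ that
$$E\int_{\pm x>T^2}\big(|U_t-s_\pm|+|\tilde U_t-s_\pm|\big)\le e^{KT-\lambda T^2}.\tag{4.2}$$
Since $\tilde U\ge U$, these two bounds give $E\|\tilde U_t-U_t\|_{L^1}\le K\delta T^5$. The process $e^{Kt}\|\tilde U_t-U_t\|_{L^1}$ is a submartingale, so Doob's inequality on unit intervals yields
$$P\Big(\sup_{t\le T}\|\tilde U_t-U_t\|_{L^1}>\alpha\Big)\le K\delta T^6/\alpha.\tag{4.3}$$

*Proof of Proposition 4.1.* We may assume $\mathcal E_0\le\varepsilon$. Put $Z=(Y-\tilde U)_+$. We combine (3.2) with the inequality $KZ\le\frac12\delta+\frac12K^2\delta^{-1}Z^2$. On $\{Z>0\}$ this gives
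$$F(Y)-F(\tilde U)-\delta\chi g(\tilde U)\le\big(-4\beta+K_2\delta^{-1}\|Z\|_\infty\big)Z+\zeta,\qquad\zeta=Kg(\tilde U)\mathbf 1_{|x|>T^2}.\tag{4.4}$$
Let $A_t=K_2\delta^{-1}\int_0^t\|Z\|_\infty ds$. We apply Itô's formula for the squared positive part [15]. The noise contributes at most $K\sigma^2\|Z\|^2+2\|B\|_{HS}^2$, and we obtain
$$d\big(e^{-2A}\|Z\|^2\big)\le e^{-2A}\Big[-2\beta\|Z\|_{H^1}^2+K\big(\|e\|^2+\|B\|_{HS}^2+\|\zeta\|^2\big)\Big]dt+dM\tag{4.5}$$
for a local martingale $M$.

Stop at the first time $\tau\le T$ at which $A$ reaches $1$ or $\mathcal E$ exceeds $\varepsilon$. By (4.2), the contribution of $\zeta$ has expectation at most $\varepsilon$. Hence
$$E\int_0^\tau\|Z\|_{H^1}^2dt\le K\varepsilon,\qquad P\Big(\sup_{t\le\tau}\|Z_t\|>\delta\Big)\le K\varepsilon\delta^{-2}=K\delta^2 .$$
Since $\|Z\|_\infty\le\|Z\|_{H^1}$, we also have
$$P(A_\tau\ge1)\le EA_\tau^2\le KT\delta^2.\tag{4.6}$$

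Now use (4.3) with $\alpha=\delta^{2/5}/16$, noting that $T^6\le\delta^{-3/10}$. Outside an event of probability $K\delta^{3/10}$ we obtain $\|(Y_t-U_t)_+\|\le\delta+\frac14\delta^{1/5}$ for all the relevant $t$. The flip gives the same bound for $(U_t-Y_t)_+$. ∎

### 4.2 Restarting

For exact solutions the initial error is even forgotten.

**Proposition 4.2.** *Take $\delta=T^{-20}$, and let $Y$ solve (1.1) with $Y_0\in\mathcal U$ and $\|(Y_0-u_0)_+\|^2\le T^{-80}$. With probability at least $1-T^{-5}$ the following holds.*

1. *We have $\|(Y_t-\tilde U_t)_+\|^2\le T^{-70}e^{-\beta t}$ for all $t\le T$.*
2. *If $u_0=H_0$, then $R(Y_t)\le R(V_t)+\log^2T$ for all $t\le T$ with $\beta t\ge\lambda R(Y_0)$.*

*Proof.* By comparison we may start $Y$ from $\max(Y_0,u_0)$, which does not change $Z_0$. By (4.6), we have $A_T<1$ outside an event of probability $KT^{-39}$. Item (1) follows on multiplying (4.5) by $e^{\beta t}$ and using the maximal inequality for nonnegative supermartingales.

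For (2), we apply Itô's formula to convex approximations of $\int e^{\lambda x}Z$. No local time term appears, because $g$ is Lipschitz. By (4.4) and $\lambda^2\le\beta$,
$$d\Big(e^{3\beta t-A_t}\!\int e^{\lambda x}Z\Big)\le e^{3\beta t}\Big(\int e^{\lambda x}\zeta\Big)dt+dM.$$
For step data, (3.1) gives $E\int e^{\lambda x}\zeta\le e^{KT-T^2/2}$. Outside a further event of probability $T^{-6}$ we thus have
$$e^{\lambda R(Y_t)}\le e^{\lambda R(\tilde V_t)}+KT^6e^{-3\beta t}\big(e^{\lambda R(Y_0)}+1\big),\qquad t\le T .$$
For the times under consideration the last term is at most $KT^6e^{-2\beta t}$.

On the other hand, $R(\tilde V_t)\ge\Gamma(V_t)\ge L_1(V_t)$. Our choice of $\lambda$ therefore gives $e^{\lambda R(\tilde V_t)}\ge T^{-6}e^{-2\beta t}$ for all $t$, outside an event of probability $T^{-6}$. Hence $R(Y_t)\le R(\tilde V_t)+K\log T$.

Finally, $R(\tilde V_t)-R(V_t)$ is nonnegative, and by (3.3) and (4.1) its mean is at most $KT^{-16}$. Outside an event of probability $KT^{-15}$ it is at most $1$ at all integer times, and both edges oscillate by at most $\log T$ between these times. ∎

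**Corollary 4.3.** *Let $U$ start from any front-like $u_0$ and put $a=R(u_0)+\log^2T$. There is a random variable $J\ge0$ with $\|J\|_4\le3\log^2T$ such that*
$$R(U_t)\le R(u_0)+\big[R(V_t^a)-a\big]+J,\qquad0\le t\le T .$$

*Proof.* By (2.1), a translate of Proposition 4.2(2) applies. The smallest admissible $J$ is thus at most $2\log^2T$ outside an event of probability $T^{-5}$. On that event we use Hölder's inequality and (3.3) with $k=20$. ∎

## 5 The diffusive limit

In this section we identify the motion of layers on a scale at which a single front is known to be thin. Put $D(t)=\operatorname{Var}R(V_t)/\ell(t)^2$. We say that $(\mathrm H_T)$ holds if, for all $t\in[t_0,T]$,
$$\Big\|\sup_{s\le t}R(V_s)\Big\|_4\le6\sqrt{D_0}\,\ell(t),\qquad\tfrac12D_0\le D(t)\le2D_0,\qquad E\omega(V_t)\le t^{-1/50}\ell(t).\tag{5.1}$$
Since $L\le R$, the first bound and symmetry give $\|R(V_t)\|_4\le12\sqrt{D_0}\,\ell(t)$.

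A sequence $(\sigma_n,T_n)$ is *admissible* if $(\mathrm H_{T_n})$ holds at $\sigma_n$ and $T_n/t_0(\sigma_n)\to\infty$. We do not require $\sigma_n\to0$. *Rescaled* variables measure time in units of $T_n$ and space in units of $\ell_n=\sigma_n\sqrt{T_n}$. We pass to subsequences freely. A bound that holds eventually along every admissible sequence holds whenever $(\mathrm H_T)$ is true and $T/t_0$ exceeds a constant.

### 5.1 Single fronts

A solution started from $H_a$ is a *decreasing front*, and one started from $1-H_a$ is an *increasing front*. The edges of the latter are by definition those of its flip.

**Proposition 5.1.** *Along an admissible sequence, consider finitely many fronts driven by the same noise, with convergent rescaled starting points. Along a subsequence their rescaled edges converge jointly in law, locally uniformly in time, and both edges of front $i$ have the same limit $X^i$.*

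*The $X^i$ are Brownian motions in a common filtration, with a common variance $D\in[\frac12D_0,2D_0]$. Fronts of opposite type have zero covariation. Fronts of the same type have zero covariation until they meet, and coincide afterwards.*

*Proof.* Put $m=\lfloor\min(T_n/t_0,\log T_n)\rfloor$ and $\tau=T_n/m$. Then $m\to\infty$ and $\tau\ge t_0$, and we may assume $D(\tau)\to D$.

*Random walks.* Let $U$ be one of the fronts, flipped if necessary. Corollary 4.3 on the $k$-th interval of length $\tau$ gives
$$R(U_{(k+1)\tau})\le R(U_{k\tau})+\xi_k+J_k,\qquad L(U_{(k+1)\tau})\ge L(U_{k\tau})-\xi_k'-J_k' .\tag{5.2}$$
Each of $\xi_k,\xi_k'$ is independent of $\mathcal F_{k\tau}$ and has the law of $R(V_\tau)$. The sum $\Delta_k=\sum_{j<k}(\xi_j+\xi_j'+J_j+J_j')$ dominates $\omega(U_{k\tau})\ge0$, and it is a submartingale by (3.4). For $k\le Km$, (5.1) gives
$$E\Delta_k\le Km\big(\tau^{-1/50}\ell(\tau)+\log^2\tau\big)=o(\ell_n).$$
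By Doob's inequality, the displacements of both edges at the times $k\tau$ are uniformly within $o(\ell_n)$ of the walk $\sum_{j<k}(\xi_j-E\xi_j)$, in probability. Between these times, Corollary 4.3 and (5.1) bound the additional error by $Km^{1/4}\ell(\tau)=o(\ell_n)$ in $L^4$. The fourth moment bound shows that each rescaled walk converges to a Brownian motion with variance $D$.

*Decorrelation.* We claim that the conditional covariance of the increments $\xi_k^i,\xi_k^j$ of two fronts is $o(\ell(\tau)^2)$, uniformly, when their restarting points are at least $\alpha\ell_n$ apart. Put $\rho=\alpha\ell_n/2$, so that $\rho/\ell(\tau)\to\infty$. Let $V'$ start from $H_0$ and be driven by a noise that equals $W$ on $[-\rho,\rho]$ and is an independent copy elsewhere. Then $V'$ is an approximate solution for $V$, with $e=0$ and
$$\|B\|_{HS}^2=2\sigma^2\int g(V'(x))^2\int_{|y|>\rho}p(x-y)^2\,dy\,dx .$$
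By (5.1), the edges of $V'$ stay in $[-\rho/4,\rho/4]$ up to time $\tau$ with probability tending to one. The defect is then at most $K\tau\rho e^{-c\rho}$, and Proposition 4.1 gives $\|V_\tau-V_\tau'\|\le1$ with probability tending to one.

By (2.1), this implies $|R(V_\tau)-R(V_\tau')|\le\omega(V_\tau)+\omega(V'_\tau)+K$. The difference is therefore $o(\ell(\tau))$ in probability, and also in $L^2$ by (5.1). Resampling the noise independently for the two fronts makes their increments independent, which proves the claim.

*Opposite types.* Adding a nonnegative function to the white noise increases $V^a$, because $p,g\ge0$. The conditional expectation of $R(V^a_\tau)$, given the integrals of the noise over finitely many disjoint rectangles, is thus a nondecreasing function of these independent variables. Harris' inequality and martingale convergence show that two such monotone functionals are nonnegatively correlated. The increments of an increasing front are monotone functionals of $-W$. For opposite types, the conditional covariance of $\xi_k^i$ and $\xi_k^j$ is therefore nonpositive.

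*Identification.* The rescaled walks and their predictable covariations are jointly tight, and their fourth moments are bounded. Any limit consists of continuous martingales $X^i$ whose brackets $\langle X^i,X^j\rangle$ are the limits of these covariations. The brackets are Lipschitz, and they are locally constant where $X^i\ne X^j$.

For opposite types we have $d\langle X^i-X^j\rangle\ge2D\,dt$. By the occupation time formula, $\{X^i=X^j\}$ is then a Lebesgue null set, so $\langle X^i,X^j\rangle=0$. For equal types, comparison shows that $X^i-X^j$ has a fixed sign. A martingale with a fixed sign is absorbed at zero. ∎

### 5.2 Several fronts

We realise the convergence in Proposition 5.1 almost surely on one probability space. Given a step function $\phi$, start a front of the matching type from each jump, and remove the limits $X^i$ in pairs when they meet. By Lévy's characterisation this produces the annihilating system $\phi_t$ with variance $D$. Its *trace* is the union of the graphs of the particles up to their removal. Several step functions can be treated simultaneously in this way.

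Random variables $\varepsilon_n\ge0$ are *negligible* if $P(\varepsilon_n>e^{-A\sqrt{\ell_n}})\to0$ for every $A$. They are negligible on an event if their product with its indicator is negligible.

**Proposition 5.2.** *Suppose that $u_n\in\mathcal U$ and that $\|(u_n-\phi(\cdot/\ell_n))_+\|$ decays faster than every power of $T_n$. Fix $\alpha,\bar t>0$. Let $O_t$ be the set of $x$ such that $\phi_t(x)=0$ and $(t,x)$ has distance more than $\alpha$ from the trace. There are negligible $\varepsilon_n$ such that the solution from $u_n$ satisfies*
$$\int_{\ell_nO_t}U_{tT_n}^2\,dx\le\varepsilon_n+T_n^{-1}e^{-\beta tT_n},\qquad0\le t\le\bar t .$$
*The same holds with the roles of $0$ and $1$ exchanged.*

*Proof.* We use §4 with $T=T_n^2$. Suppose first that $u_n=\phi(\cdot/\ell_n)$. We say that $U$ *follows* $\phi$ up to time $s$ if, for every $\alpha>0$, the integral of $|U_{tT_n}-\phi_t(\cdot/\ell_n)|^2$ outside the rescaled $\alpha$-neighbourhood of the trace is negligible, uniformly in $t\le s$. Single fronts have this property by Proposition 5.1 and (2.1).

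*Gluing.* Partition the jumps of $\phi$ into blocks $b$, each of which is the set of signed jumps of a step function $\phi^b$. Let $U^b$ be the corresponding solutions and put $Y=j+\sum_bU^b$, where the integer $j$ is chosen so that $Y_0=u_n$. Then $Y$ is an approximate solution. Its defect is controlled by the $L^2$ norms of
$$\sum_bF(U^b)-F(Y)\qquad\text{and}\qquad\sum_bg(U^b)-g(Y).\tag{5.3}$$

Suppose that each $U^b$ follows $\phi^b$ up to time $s$, and consider the event that the traces of the blocks are disjoint up to that time. On this event $\phi_t=j+\sum_b\phi^b_t$. Near the trace of a block $b_0$ we have $j+\sum_{b\ne b_0}\phi_t^b=0$, because $\phi_t$ and $\phi_t^{b_0}$ have the same jumps there. Since $F$ and $g$ are Lipschitz and vanish at $0$ and $1$, the expressions (5.3) are bounded there by $K\sum_{b\ne b_0}|U^b-\phi^b|$. Away from all traces they are bounded by $K\sum_b|U^b-\phi^b|$.

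The defect is hence negligible on this event. Proposition 4.1 with $\varepsilon=e^{-A\sqrt{\ell_n}}$ shows that $U$ follows $\phi$ up to time $s$ on it.

*Two fronts.* Let $\phi$ be the indicator of a bounded interval; the opposite case follows by the flip. Let $U^1,U^2$ be the fronts from its endpoints, and let $\tau$ be the meeting time of their limits. By gluing, $U$ follows $\phi$ up to each rational time $s$ on the event $\{s<\tau\}$.

Comparison gives $U\le\min(U^1,U^2)$ at all times. This confines $U$ to a neighbourhood of the meeting point at times close to $\tau$. Since $X^2-X^1$ is a Brownian motion, there are rational times $s'>\tau$ arbitrarily close to $\tau$ at which $X^2<X^1$. On this event $\|U_{s'T_n}\|$ is negligible. It remains so afterwards, by Proposition 4.1 applied at time $s'T_n$ with the zero solution as reference. Thus $U$ follows $\phi$.

*Many fronts.* Group each particle with its annihilation partner, leaving those that survive until $\bar t$ as singletons. The resulting traces are almost surely disjoint. There are only finitely many possible partitions, and we apply the gluing step to each of them. This proves the result for step data.

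*General data.* Let $\tilde U$ be the tilted solution from $\phi(\cdot/\ell_n)$, with $\delta=T^{-20}$. By (4.1), the total variation distance between the tilted and untilted noise tends to zero. By (4.3), the tilted single fronts have the same limits $X^i$. The argument above used only these limits and events whose probability tends to one, so $\tilde U$ follows $\phi$ as well. The claim now follows from Proposition 4.2(1). ∎

We will use the following consequence of the Karlin–McGregor formula; see [12]. Consider three independent Brownian motions with variance $D\in[\frac12D_0,2D_0]$, started from $x_1<x_2<x_3$ in a fixed bounded set. For $t\ge1$,
$$P(\text{no collision up to time }t)\asymp t^{-3/2}\prod_{i<j}(x_j-x_i).\tag{5.4}$$
The lower bound persists if both final gaps are required to exceed $4\sqrt t$.

**Lemma 5.3.** *Let $\phi$ be a step function that equals $1$ on $(-\infty,-2)$ and $0$ on $(3,\infty)$. Then $E\int(\phi_t-\phi)=0$. For $t\ge1$, the probability that $\phi_t$ has more than one jump is at most $Kt^{-3/2}$, with $K$ independent of $\phi$.*

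*Proof.* The integral is an alternating sum of particle displacements and hence a martingale. For the second claim, realise the annihilating particles as the clusters of odd size in a coalescing system started from the jumps $x_1<\dots<x_N$. If there are at least three clusters, let $i$ be the last index in the first one. The paths from $x_i,x_{i+1},x_N$ have then not met. By (5.4) this has probability at most $K(x_{i+1}-x_i)t^{-3/2}$, and we sum over $i$. ∎

## 6 The induction over scales

Our goal in this section is the following result.

**Proposition 6.1.** *For small $\sigma$, the hypothesis $(\mathrm H_T)$ holds for every $T$. The limit $D_\infty=\lim_{t\to\infty}D(t)$ exists, and $D_\infty\to D_0$ as $\sigma\to0$.*

### 6.1 Pure intervals

We write
$$\theta(t)=\inf_{u_0\in\mathcal U}P\big(U_t\text{ is pure on }[-\ell(t),\ell(t)]\big).$$

**Lemma 6.2.** *There is $\theta_*>0$ with the following property. For each $\gamma>0$ and small $\sigma$, $(\mathrm H_T)$ implies $\theta(t)\ge\theta_*$ for $e^{\gamma/\sigma^2}\le t\le T$.*

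*Proof.* Let $N$ be a large even integer and $s\in[N^2/2,N^2]$. Consider two Brownian motions started from $\pm1$. By the reflection principle, with probability at least $2c/N$ they do not meet before time $s$ and end on opposite sides of $[-N-1,N+1]$. Here $c$ does not depend on $N$.

Suppose that $(\mathrm H_t)$ holds and $t/t_0$ is large. By Proposition 5.2, a profile that is pure on $[-\ell(t),\ell(t)]$ is pure on $[-N\ell(t),N\ell(t)]$ a time $st$ later with probability at least $c/N$, for each integer $s$ in the range above. We inspect the solution at the times $t,2t,\dots,\frac12N^2t$ and stop at the first success. This gives
$$\theta(N^2t)\ge\frac cN\Big(1-(1-\theta(t))^{N^2/2}\Big)\ge\min\Big(\frac{cN}4\theta(t),\frac c{2N}\Big).$$
Fix $N\ge8/c$ and put $\theta_*=c/(2N)$. Then $\theta(N^2t)\ge\min(2\theta(t),\theta_*)$.

By Proposition 3.3(1) and the Markov property, for any $\gamma'>0$ and small $\sigma$ we have $\theta\ge e^{-\gamma'/\sigma^2}$ on $[\sigma^{-2.15},N^2\sigma^{-2.15}]$. Any $t\ge e^{\gamma/\sigma^2}$ is reached from this interval by at least $\gamma/(4\sigma^2\log N)$ multiplications by $N^2$. It remains to take $\gamma'$ small. ∎

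**Lemma 6.3.** *Consider an admissible sequence with $T_ne^{-\gamma/\sigma_n^2}\to\infty$, where the $\sigma_n$ are small enough for Lemma 6.2. For all $s,\varepsilon>0$ there is $\alpha>0$ such that*
$$\liminf_n\inf_{u_0\in\mathcal U}P\big(U_{sT_n}\text{ is pure on }[-\alpha\ell_n,\alpha\ell_n]\big)\ge1-\varepsilon .$$
*The constant $\alpha$ does not depend on the sequence.*

*Proof.* Pick $k$ with $(1-\theta_*)^k\le\varepsilon/2$. Let the rescaled interval $[0,s]$ end with $k$ consecutive periods of rapidly decreasing lengths $1\ge s_1\gg\dots\gg s_k$. Given the past, the solution is pure on the rescaled interval $[-\sqrt{s_j},\sqrt{s_j}]$ at the end of period $j$ with probability at least $\theta_*$.

We choose $s_{j+1}+\dots+s_k$ very small compared with $s_j$. By Proposition 5.2, the first success then implies purity on $[-\sqrt{s_k},\sqrt{s_k}]$ at time $s$, with limiting probability at least $1-\varepsilon/2$. Take $\alpha=\sqrt{s_k}$. ∎

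### 6.2 Contraction of the width

**Lemma 6.4.** *For each $r\in(2,3)$ there is an integer $\Lambda\ge2$ with the following property. Fix $\gamma>0$. There is $C=C(r,\gamma)$ such that, for all $\sigma$ small enough for Lemma 6.2, the conditions $(\mathrm H_T)$, $T\ge Ce^{\gamma/\sigma^2}$ and $\omega(u_0)\le\ell(T)$ imply*
$$E\,\omega(U_{\Lambda T})^r\le\tfrac12\ell(T)^r .$$

*Proof.* It suffices to bound the limit superior along any sequence as in Lemma 6.3. We use rescaled variables and assume that the initial edges lie in $[0,1]$. Fix $\varepsilon>0$. By (5.1) there is $s\in(0,\frac12)$ such that, outside an event of probability $\varepsilon$, the edges of a decreasing front stay within $\frac1{32}$ of their starting point for a time $s$.

*Squeezing.* By Corollary 4.3, the edges of $U$ lie in $[-1,2]$ at time $s$, outside an event of probability $2\varepsilon+o(1)$. Cut $[-2,3]$ into equal cells, so small that each is pure at time $s$ with probability at least $1-\varepsilon-o(1)$.

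Let $\overline\phi$ vanish on the $0$-pure cells and on $(3,\infty)$, and equal $1$ elsewhere. Let $\underline\phi$ equal $1$ on the $1$-pure cells and on $(-\infty,-2)$, and vanish elsewhere. Then
$$\underline\phi\le\overline\phi,\qquad E\int(\overline\phi-\underline\phi)\le5\varepsilon+o(1).$$
On the event above, the solution lies between these two functions up to errors that decay faster than every power of $T_n$.

*Collapse.* We condition on the solution at time $s$. There are finitely many possible pairs $(\underline\phi,\overline\phi)$, and we apply Proposition 5.2 to both members of the pair. The two annihilating systems are ordered, by comparison. Lemma 5.3 and Markov's inequality show that at time $\Lambda-s$ each has a single jump, and that these jumps are at most $\frac18$ apart, outside an event of probability $K\Lambda^{-3/2}+K\varepsilon+o(1)$.

The solution then lies between $H_y$ and $H_{y+3/16}$ for some $y$, up to negligible errors. Its unscaled width is $O(\ell_n)=o(T_n)$ in probability, so Proposition 4.2(2) applies to the last period of length $s$. The final rescaled width $\omega_n$ is thus at most $\frac14+o(1)$, outside a further event of probability $2\varepsilon+o(1)$. Letting $\varepsilon\to0$ gives
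$$\limsup_nP(\omega_n>\tfrac13)\le K\Lambda^{-3/2}.$$

*Moments.* Corollary 4.3 and Proposition 5.1 give $\limsup_nP(\omega_n>z)\le Ke^{-cz^2/\Lambda}$. Applying Corollary 4.3 a total of $\Lambda$ times shows that $\omega_n$ is bounded in $L^4$. Hence
$$\limsup_nE\omega_n^r\le3^{-r}+K\int_0^\infty z^{r-1}\min\big(\Lambda^{-3/2},e^{-cz^2/\Lambda}\big)dz\le\tfrac19+K\Lambda^{(r-3)/2}(\log\Lambda)^{r/2}.$$
This is less than $\frac12$ for large $\Lambda$. ∎

Given $t_*\ge Ce^{\gamma/\sigma^2}$, put $\bar w=\ell(t_*)$ and define the *skeleton* of a solution by
$$s_0=0,\qquad w_k=\max\{\omega(U_{s_k}),\bar w\},\qquad s_{k+1}=s_k+\Lambda w_k^2/\sigma^2 .$$
Whenever $(\mathrm H_T)$ holds for $T=w_k^2/\sigma^2$, Lemma 6.4 gives
$$E\big[\omega(U_{s_{k+1}})^r\,\big|\,\mathcal F_{s_k}\big]\le\tfrac12w_k^r.\tag{6.1}$$
If the first bound in (5.1) holds up to a time $t\ge t_0$, then Corollary 4.3 with horizon $\max(t-s_k,t_0)$ gives
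$$E\big[\omega(U_t)^4\,\big|\,\mathcal F_{s_k}\big]\le Kw_k^4\qquad\text{on }\{s_k\le t<s_{k+1}\}.\tag{6.2}$$

*Proof of Proposition 6.1.* Put $n=14^4$. By Proposition 3.2, $(\mathrm H_{nt_0})$ holds for small $\sigma$, and $D(t)\to D_0$ uniformly on $[t_0,nt_0]$ as $\sigma\to0$. The last bound in (5.1) even holds up to time $e^{c_0/(3\sigma^2)}$. We assume $(\mathrm H_T)$ for some $T\ge nt_0$ and verify (5.1) for $t\in[T,2T]$.

*The maximum.* Put $\tau=t/n$ and use (5.2) for $V$. The sum $S=\sum_{k<n}\xi_k$ satisfies
$$\|S-ES\|_4\le\big(2\sqrt n+24n^{1/4}\big)\sqrt{D_0}\,\ell(\tau).$$
We bound the partial sums by Doob's inequality, and the largest of the $n$ excursions between grid times by $6n^{1/4}\sqrt{D_0}\,\ell(\tau)$. The means and the errors $J_k$ contribute $o(\ell(t))$ as $\sigma\to0$. Hence
$$\Big\|\sup_{s\le t}R(V_s)\Big\|_4\le\Big(\tfrac83+38n^{-1/4}+o(1)\Big)\sqrt{D_0}\,\ell(t)\le6\sqrt{D_0}\,\ell(t).$$

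*The variance.* The variable $S+\sum J_k-R(V_t)$ is nonnegative. By (3.4) its mean is at most $K\tau^{-1/50}\ell(\tau)$, and its $L^4$ norm is at most $K\ell(\tau)$. Interpolation gives
$$\big|\sqrt{D(n\tau)}-\sqrt{D(\tau)}\big|\le K\tau^{-1/150}.\tag{6.3}$$
Summing this over the scales $t/n^j$ down to $[t_0,nt_0]$ shows that $D(t)=D_0+o(1)$ as $\sigma\to0$, uniformly in $t$.

*The width.* We may assume $t\ge e^{c_0/(3\sigma^2)}$. Take $r=\frac52$, $\gamma=c_0/12$ and $t_*=e^{2\gamma/\sigma^2}\le\sqrt t$. Let $\nu$ be the first index in the skeleton of $V$ with $s_{\nu+1}>t$. This is a stopping time, and $\nu\le t/t_*$.

For $k<\nu$ we have $w_k^2/\sigma^2\le t/\Lambda\le T$. So (6.1) applies, and $w_k^r$ increases by at most $\bar w^r$ in conditional mean at each step. Hence $Ew_\nu^r\le\bar w^r(1+t/t_*)$, and (6.2) gives
$$E\omega(V_t)\le K\bar w\,(t/t_*)^{2/5}=K(t/t_*)^{-1/10}\ell(t)\le Kt^{-1/20}\ell(t).$$
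This is at most $t^{-1/50}\ell(t)$ for small $\sigma$, which closes the induction.

*The limit.* By (6.3), $D(n^kt)$ converges as $k\to\infty$, uniformly for $t$ in compact subsets of $[t_0,\infty)$. Apply Proposition 5.1 with $T_k=n^kt$. By uniform integrability, $D(sT_k)$ tends to the same number for all $s>0$ along a subsequence. The limit of $D(n^kt)$ therefore does not depend on $t$. ∎

*Proof of Theorems 2.1(2), 2.2 and 2.3.* For fixed small $\sigma$, every sequence $T_n\to\infty$ is now admissible, and the variance in Proposition 5.1 is $D_\infty$. Put $D_\sigma=\sigma^2D_\infty$. By Corollary 4.3, the edges of a front-like solution are squeezed between those of two decreasing fronts with the same limit. This gives Theorem 2.1(2). Theorem 2.2 follows from Proposition 5.2 on letting $\alpha\to0$, and the first claim of Theorem 2.3 is Lemma 6.3. Under an invariant law, letting $t\to\infty$ shows that the profile is almost surely equal to $0$ or $1$ on each bounded interval. ∎

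## 7 The stationary front

In this section we prove the remaining parts of Theorem 2.1.

### 7.1 Recurrence

**Lemma 7.1.** *Let $r\in(2,3)$ and $0<\alpha<r-2$. With $\bar w$ as in the skeleton and $w=\max(\omega(u_0),\bar w)$, we have*
$$E\omega(U_t)^\alpha\le K\bar w^\alpha+K\min\big\{w^\alpha,\;w^r(\sigma^2t)^{-(r-\alpha)/2}\big\},$$
*where $K$ does not depend on $\sigma$ or $\bar w$.*

*Proof.* Let $\nu$ be the first $k\ge1$ with $w_k=\bar w$. Put $\bar T=\Lambda\bar w^2/\sigma^2$ and $\Sigma=s_\nu/\bar T=\sum_{k<\nu}(w_k/\bar w)^2$. By (6.1) we have $\|w_k\mathbf 1_{k<\nu}\|_r\le2^{-k/r}w$, and hence $\|\Sigma\|_{r/2}\le K(w/\bar w)^2$. During this excursion $w_k\le\bar w\sqrt\Sigma$.

By (6.2), it suffices to bound the $\alpha$-th moment of the value $w_k$ that is current at time $t$. The initial excursion contributes at most $\bar w^\alpha E[\Sigma^{\alpha/2};\Sigma>t/\bar T]$, which gives the second term.

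Later excursions start from $\bar w$, at times that are at least $\bar T$ apart. One that starts in $(t-(j+1)\bar T,t-j\bar T]$ must have $\Sigma>j$ in order to reach time $t$. It therefore contributes at most $K\bar w^\alpha(1+j)^{-(r-\alpha)/2}$. This is summable in $j$, since $r-\alpha>2$. ∎

In particular, $\sup_tE\omega(U_t)^\alpha<\infty$ for every $\alpha<1$.

**Lemma 7.2.** *Fix $\gamma>0$ and put $\Xi=e^{\gamma/\sigma^2}$. For small $\sigma$, all front-like $u_0$ and all $t\ge\Xi(1+\omega(u_0))^3$, we have*
$$E\omega(U_t)^{1/4}\le\Xi,\qquad P\big(\operatorname{dist}(U_t)\le\eta\big)\ge1/\Xi .$$

*Proof.* Use Lemma 7.1 with $r=\frac52$, $\alpha=\frac14$ and $t_*=e^{2\gamma'/\sigma^2}$, where $\gamma'$ is much smaller than $\gamma$. This gives the first bound. It also shows that, at any time after $t/2$, the width is at most $K\bar w$ with probability at least $\frac12$.

Suppose now that the width is at most $w$, where $w\ge\sigma^{-0.06}$, and put $T=w^2/\sigma^2$. Then $T/t_0\to\infty$ as $\sigma\to0$. By Corollary 4.3, the edges are squeezed between two decreasing fronts. By Proposition 5.1, their limits coalesce before rescaled time $1$ with probability bounded away from zero. The width at time $T$ is thus at most $w/2$ with probability at least $c$, where $c$ does not depend on $\gamma'$.

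After at most $K\gamma'/\sigma^2$ such halvings we can apply Proposition 3.3(2). The whole procedure has a deterministic duration of at most $K\bar w^2/\sigma^2\le t/2$, and we start it so that it ends at time $t$. Its probability is at least $e^{-K\gamma'/\sigma^2}\ge1/\Xi$. ∎

*Proof of Theorem 2.1(1).* Here constants may depend on $\sigma$. We work on the set of $u\in\mathcal U$ with $u-H_0\in L^1$, modulo translations, with the metric $\inf_y\|u-u'(\cdot-y)\|_{L^1}$. This space is complete and separable, and recentring by $\Gamma$ is a homeomorphism onto $\{\Gamma=0\}$.

We claim that two solutions with initial widths at most $M$ can be coupled so that their distance at time $T$ tends to zero in probability as $T\to\infty$, uniformly over the data. We make up to $T^{1/100}$ consecutive attempts, each of duration $\sqrt T$. By Lemma 7.1, both widths are at most $T^{1/8}$ at the start of every attempt, outside an event of probability $KT^{1/100-1/32}$.

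In an attempt we first run the solutions independently for a time $\sqrt T/2$. By Lemma 7.2, both then have $\operatorname{dist}\le\eta$ with probability at least $\Xi^{-2}$. In that case we perform $k=\lceil80\log_2T\rceil$ steps of length $t_1$. Before each step we centre both profiles, and we then drive them by the same noise. Translation invariance ensures that each solution has the correct law modulo translations.

By (3.6), all these steps are regular and the final $L^2$ distance is at most $2^{-k/2}$ with probability at least
$$\big(1-2e^{-c_0/\sigma^2}\big)^k-2^{-k/2}\ge\tfrac12T^{-1/200}.$$
So some attempt succeeds with probability tending to one. After the first success we keep the same noise for both centred profiles. By (3.3), they belong to $\mathcal A_T$ with probability tending to one. Proposition 4.1 then bounds their $L^2$ distance at time $T$ by $T^{-4}$, and (4.2) turns this into an $L^1$ bound. The claim follows.

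The widths $\omega(U_s)$, $s\ge0$, are tight. The claim therefore shows that the laws of $U_t$ form a Cauchy family in the Prokhorov metric, and that the limit $\pi_\sigma$ does not depend on $u_0$. By Fatou's lemma, $\int\omega^\alpha d\pi_\sigma<\infty$ for all $\alpha<1$. By (3.1) the dynamics is Feller, so $\pi_\sigma$ is invariant. Uniqueness follows from the convergence. ∎

*Proof of Theorem 2.1(3).* Use Lemma 7.2 with $\gamma=c_0/60$, which gives $\int\omega^{1/4}d\pi_\sigma\le\Xi$. Start from $\pi_\sigma$ and inspect the solution after each of $\lceil\Xi^2\rceil$ periods. Their common length is the smallest multiple of $t_1$ above $\Xi(1+\Xi^{16})^3$.

Outside an event of probability $K/\Xi$, every period starts with a width of at most $\Xi^{16}$. By Lemma 7.2, outside a further event of probability $e^{-\Xi}$, some period ends with $\operatorname{dist}\le\eta$. All later steps are regular, outside an event of probability $K\Xi^{51}e^{-c_0/\sigma^2}$. Stationarity gives $\pi_\sigma(\operatorname{dist}>\eta)\le K/\Xi$. The second bound follows by starting from $\pi_\sigma$ and iterating (3.5) over $\lceil\log_2(1/\sigma)\rceil$ steps. ∎

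### 7.2 The heavy tail

*Proof of Theorem 2.1(4).* The upper bounds follow from Lemma 7.1. Since $\operatorname{dist}^2\le K(1+\omega)$, it remains to bound $\pi_\sigma(\operatorname{dist}^2>w)$ from below. Here $\sigma$ is fixed. Let $G_w$ be the set of profiles that, for some $y$, are $0$-pure on $[y-2w,y-w]$ and $1$-pure on $[y+w,y+2w]$.

*Positivity.* We first show that $\pi_\sigma(G_w)>0$ for large $w$. The solution satisfies a linear equation $dU=[\partial_{xx}U+aU]dt+bU\,dW^Q$ with bounded predictable $a$ and $b$. The Feynman–Kac formula and the flip show that $0<U_t<1$ almost everywhere for $t>0$. Hence $\pi_\sigma$-almost every profile $u$ satisfies $0<u<1$ almost everywhere.

The function $k=p*(\mathbf 1_{[0,3w]}-\mathbf 1_{[-3w,0]})$ is positive on $[w,2w]$ and negative on $[-2w,-w]$. Add the drift $As^{-1}k\,g(U)$ on the time interval $[0,s]$, which changes the law to an equivalent one. As $s\to0$, the mild formulation shows that $U_s$ converges in probability in $L^2_{\rm loc}$ to the time-$A$ flow of $\dot u=k(x)g(u)$. For large $A$ this limit lies in $G_w$. So for $\pi_\sigma$-almost every $u$ there is a rational $s$ with $P_u(U_s\in G_w)>0$, and invariance gives $\pi_\sigma(G_w)>0$.

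*One stage.* There is $c>0$ such that the following holds for all large $N$, all $w\ge w_1(N)$ and all $u\in G_w$. With probability at least $cN^{-3}$, we have $\operatorname{dist}(U_t)^2\ge w/13$ for all $t\le N^2w^2/\sigma^2$, and the final profile lies in $G_{Nw}$.

To see this, take $\ell_n=w$ and $y=0$. Apply Proposition 5.2 with $1-\mathbf 1_{(-2,-1)}$ as upper bound and $\mathbf 1_{(1,2)}$ as lower bound. Let $X^1,\dots,X^4$ be the limits from $-2,-1,1,2$. The paths $X^2$ and $X^3$ have the same type. With positive probability they coalesce before time $1$, while the gaps $X^2-X^1$ and $X^4-X^3$ stay above $\frac12$ and end in $[1,2]$.

By (5.4), with further probability at least $cN^{-3}$, both gaps stay above $\frac12$ until time $N^2$ and end above $3N$. On this event the solution is always close to $0$ on an interval of length $w/3$, and close to $1$ on another such interval further to the right. Since $\Phi$ is decreasing, this gives $\operatorname{dist}\ge\frac12\sqrt{w/3}-o(1)$. The final profile lies in $G_{Nw}$.

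*Counting.* Put $w_j=N^{j-1}w_1$. Choose $M$ so that $\mathcal B=G_{w_1}\cap\{\operatorname{dist}^2\le M\}$ has positive measure. From any profile in $\mathcal B$, the stages at the scales $w_1,\dots,w_k$ all succeed with probability at least $(cN^{-3})^k$. The last of them occupies a deterministic time interval $I_k$ of length at least $w_k^2+1$.

Consider the stationary process. Count the integers $i\in I_k$ for which $U_{-i}\in\mathcal B$ and the $k$ stages started at time $-i$ all succeed. The mean of this count is at least $\pi_\sigma(\mathcal B)w_k^2(cN^{-3})^k$. If the count is nonzero, then $\operatorname{dist}(U_0)^2\ge w_k/13$.

A successful run cannot visit $\mathcal B$ during a stage with $w_j>13M$. The count is therefore bounded by a constant that does not depend on $k$. We conclude that
$$\pi_\sigma\big(\operatorname{dist}^2\ge w_k/13\big)\ge c_N\,w_k^{-1-\log(1/c)/\log N}.$$
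Since $N$ can be taken arbitrarily large, the result follows. ∎

## A Estimates

We prove the results of §3.2. Throughout, $\bar u$ denotes a solution with $\sigma=0$.

### A.1 Solutions near the front

For $\|u_0-\Phi\|\le M$ and on a fixed time interval, Itô's formula gives
$$d\|U-\bar u\|^2\le\big[-2\|\partial_x(U-\bar u)\|^2+K\|U-\bar u\|^2+K\sigma^2\big]dt+dM_t.$$
The martingale satisfies $d\langle M\rangle_t\le K\sigma^2dt$ as long as $\|U-\bar u\|\le1$. For fixed $s,\alpha>0$, the exponential martingale inequality therefore yields
$$P\Big(\sup_{t\le s}\|U_t-\bar u_t\|^2+\int_0^s\|U_t-\bar u_t\|_{H^1}^2dt>\alpha\Big)\le e^{-c/\sigma^2}.\tag{A.1}$$

*Proof of Proposition 3.1.* The operator $\partial_{xx}+f'(\Phi)$ is self-adjoint and nonpositive. Its kernel is spanned by $\Phi'$, and it has a spectral gap $\beta_1>0$. Let $S(t)$ be its semigroup. By the implicit function theorem, each $\Phi+v$ with $\|v\|$ small has a unique nearest translate $\Phi(\cdot-\vartheta)$. The map $v\mapsto\vartheta$ is Lipschitz, with $\vartheta=-\langle v,\Phi'\rangle/\|\Phi'\|^2+O(\|v\|^2)$. Centred profiles have $v\perp\Phi'$.

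We choose $t_1$ large, then $\eta$ small, and then $\sigma$ small. The constants $K$ in this proof may depend on $t_1$. Put $v_t=U_t-\Phi$. By Itô's formula and the Burkholder–Davis–Gundy inequality, the quantity $\sup_{t\le t_1}\|v_t\|+(\int_0^{t_1}\|v_t\|_{H^1}^2dt)^{1/2}$ has $L^k(P)$ norm at most $K_k(\|v_0\|+\sigma)$. The nonlinear remainder has norm at most $K\|v\|_\infty\|v\|$. Hence
$$v_{t_1}=S(t_1)v_0+\sigma\int_0^{t_1}S(t_1-s)g(\Phi)\,dW^Q_s+\mathrm{Res},\tag{A.2}$$
where $\|\mathrm{Res}\|$ has $L^8(P)$ norm at most $K(\|v_0\|^2+\sigma^2)$. This gives (3.5).

Call the step regular if $\|v_{t_1}\|\le\eta$ and $\int_0^{t_1}\|v_t\|_\infty dt\le\sqrt\eta$. The solution with $\sigma=0$ satisfies both bounds with a factor $\frac12$ to spare. So (A.1) gives the required probability.

The difference $\Delta=U-\hat U$ solves the linearised equation with two additional terms. One is a potential bounded by $K(|v|+|\hat v|+\sigma^2)$, and the other is a noise term bounded by $K\sigma|\Delta|$. The moments of $\sup_{t\le t_1}\|\Delta_t\|$ are of order $\|\Delta_0\|$. Since $\Delta_0\perp\Phi'$, Duhamel's formula gives
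$$\big(E\|\Delta_{t_1}\|^2\big)^{1/2}\le\big(e^{-\beta_1t_1}+K(\eta+\sigma)\big)\|\Delta_0\|.$$
The smoothing of the heat semigroup and $p\in H^1$ give $E\|\partial_x\hat v_{t_1}\|^2\le K(\eta+\sigma)^2\le1$. When both steps are regular, we have
$$\|u^+-\hat u^+\|+|\vartheta-\hat\vartheta|\le K_0\big(1+\|\partial_x\hat v_{t_1}\|\big)\|\Delta_{t_1}\|,$$
with $K_0$ independent of $t_1$. The Cauchy–Schwarz inequality now gives (3.6). ∎

Suppose that $u_0\in\mathcal U$ and $u_0-\Phi\in L^2$. By [9], $\bar u_t$ converges uniformly to a translate of $\Phi$. The convergence also holds in $L^2$, because $f'$ is negative near $0$ and $1$. For $u_0=H_0$ the limit is $\Phi$, by symmetry.

The set $\mathcal C_b=\{u:\Phi(\cdot+b)\le u\le\Phi(\cdot-b)\}$ is mapped to a relatively compact subset of $\Phi+L^2$ at time $1$. Together with the local stability above, this gives a time $t_2=t_2(b)$ such that
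$$\operatorname{dist}(\bar u_t)\le\eta/2\qquad\text{for all }t\ge t_2\text{ and }u_0\in\mathcal C_b.\tag{A.3}$$

*Proof of Proposition 3.2.* By (A.1), $V$ is within $\eta$ of $\Phi$ at some fixed time, outside an event of probability $e^{-c_0/\sigma^2}$; we decrease $c_0$ if necessary. From that time on we iterate Proposition 3.1. This gives centred profiles $u_j$ and phase increments $\vartheta_j$. After an irregular step, or a failed start, we reset the profile to $\Phi$ and set the increment to zero. The result is a Markov chain that describes $V$ until the first reset. By (3.5), $\|u_j-\Phi\|$ has $L^8(P)$ norm at most $2^{-j}+K\sigma$.

*Edges.* Put $m(u)=\int e^{\lambda x}u+\int e^{-\lambda x}(1-u)$. By (3.2) and $U^2\le\Phi+U\|v\|_\infty$, together with their flipped versions, the drift of $m(U_t)$ during a step is at most
$$\big(-3\beta+K\|v_t\|_\infty\big)m(U_t)+K.$$
For $t_1$ large and $\eta$ small, this gives $E[m(u^+);\text{regular step}]\le\frac12m(u)+K$. Hence $E[m(u_j);\text{no reset so far}]\le K$.

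Before the first reset, both edges of $V$ at step $j$ are within $\lambda^{-1}\log(\lambda m(u_j))$ of the accumulated phase. The probability of a reset before time $t\ge1$ is at most $Kte^{-c_0/\sigma^2}$, and on that event we use (3.3). This proves the bound on $E\omega(V_t)$. It also shows that, up to time $nt_0$, the maximal distance between $R(V_t)$ and the accumulated phase is $O(\log(1/\sigma))$ in $L^4$.

*Phase.* By (A.2), we have $\vartheta_j=G_j+\rho_j$ with $\|\rho_j\|_4\le K(2^{-j}+\sigma^2)$. Here
$$G_j=-\sigma\|\Phi'\|^{-2}\int\langle g(\Phi)\Phi',dW^Q\rangle,$$
where the integral is taken over step $j$ in the centred frame. The $G_j$ are increments of a Brownian motion with variance $\sigma^2D_0$.

Group the steps into blocks of length $\lceil\sigma^{-3/2}\rceil$, so that there are $n_b\le K\sigma^{-0.6}$ blocks. The sum of $|\rho_j|$ over a block has $L^4$ norm at most $K$ for the first block and at most $K\sigma^{1/2}$ for the others.

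By symmetry, the chain started from $\Phi$ has phase increments of mean zero. Couple to this chain by (3.6). The conditional mean of the sum of the $\rho_j$ over a block that starts from $u$ is then at most $K\|u-\Phi\|+K\sigma$ in absolute value. After the first block this has $L^4$ norm at most $K\sigma$. Burkholder's inequality gives
$$\Big\|\max_k\Big|\sum_{j\le k}\rho_j\Big|\Big\|_4\le K\big(1+n_b^{1/2}\sigma^{1/2}+n_b\sigma\big)\le K,$$
which completes the proof. ∎

### A.2 Inexpensive controls

For a bounded deterministic function $\psi(t,x)$, the *controlled solution* has the additional drift $kg(U)$ with $k=p*\psi$. The *cost* of the control is $\iint\psi^2$. Suppose that an event has probability at least $\frac12$ for the controlled solution. By Girsanov's theorem and Cauchy–Schwarz, its probability for (1.1) is at least $\frac14\exp(-\sigma^{-2}\iint\psi^2)$. It therefore suffices to produce the events in Proposition 3.3 with probability tending to one, at a cost of at most $\gamma/2$.

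The convolution $\Theta_t=\sigma\int_0^te^{(t-s)(\partial_{xx}-1)}g(U_s)\,dW^Q_s$ has a bounded integrand. By Kolmogorov's criterion, its supremum over any unit square has moments of order $\sigma$. With probability tending to one, we thus have $|\Theta|\le\sigma^{0.9}$ on the box $\{t\le\sigma^{-1},\,|x|\le\sigma^{-2}\}$. On this box, $y=U-\Theta$ then solves
$$y_t=y_{xx}+f(y)+kg(y)+O(\sigma^{0.9}).\tag{A.4}$$
We use subsolutions of the type introduced in [9]. For $z\in[0,1]$ and $\varepsilon>0$, the bound $f'\le-4\beta+Kg$ gives
$$f(z)-f(z-\varepsilon)-kg(z-\varepsilon)\le-4\beta\varepsilon+(K_3\varepsilon-k)g(z)+K\varepsilon(\varepsilon+|k|).\tag{A.5}$$

*Proof of Proposition 3.3(1).* Fix a large $r_0\ge24/\gamma$.

*Nucleation.* We first take $\sigma=0$. We claim that, for each $u_0\in\mathcal U$, a control of cost at most $\gamma/4$ brings the solution within $\frac14r_0^{-6}$ of $0$ or $1$ on some interval of length $4r_0$.

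The following energy argument is from [11]. With the weight $\rho=e^{-|x|/j}$, the energy $\int\rho(\frac12\bar u_x^2-\int_0^{\bar u}f)$ is bounded for $t\ge1$. Its derivative is at most $-\frac12\int\rho\bar u_t^2+K/j$, where $\bar u_t$ now denotes the time derivative. Letting $j\to\infty$, we see that $\bar u$ converges locally uniformly to an equilibrium $u_*$ along some sequence of times. If $u_*$ is $0$, $1$ or a heteroclinic, no control is needed.

Otherwise $u_*$ is periodic or equal to $\frac12$, with range $[m,1-m]$ for some $m>0$. The linearisation at $u_*$ has a positive principal Dirichlet eigenvalue on a large interval, because $u_*'$ changes sign or $f'(\frac12)>0$. An arbitrarily small nonnegative control lifts the solution from $u_*$ strictly above $u_*$. It then lies above the subsolution obtained by adding a small multiple of the principal eigenfunction to $u_*$.

The solution from this subsolution increases to an equilibrium that lies strictly above $u_*$. This equilibrium must be $1$, since the ranges of all periodic equilibria are symmetric about $\frac12$. Continuous dependence now proves the claim.

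The solutions at time $1$ form a relatively compact set for locally uniform convergence. So finitely many controls, times and intervals suffice for all $u_0$. By (A.4), the same controls achieve the accuracy $\frac12r_0^{-6}$ for $y$ when $\sigma$ is small.

*Growth.* By symmetry we may assume that $y\ge1-\frac12r_0^{-6}$ on $[-2r_0,2r_0]$ at a bounded time. From that time on, let $r'=r^{-7}$ with initial value $r_0$, and use the control $\psi=r^{-5}\mathbf 1_{[-3r,3r]}$. Its cost is at most $\int_{r_0}^\infty6r^{-2}dr\le\gamma/4$, and $\frac12r^{-5}\le k\le r^{-5}$ on $[-2r,2r]$.

Put $z=\Phi(x-r)-\Phi(x+r)$ and $\underline y=z-r^{-6}$. We have $z_{xx}+f(z)=O(e^{-cr})$, so (A.5) gives
$$\underline y_t-\underline y_{xx}-f(\underline y)-kg(\underline y)\le-2\beta r^{-6}\qquad\text{for }|x|\le2r .$$
Up to time $\sigma^{-0.8}$ we have $r\le2\sigma^{-0.1}$, so this dominates the error in (A.4). Moreover, $\underline y\le-\sigma^{0.9}\le y$ at $|x|=2r$. Hence $y\ge\underline y$. During the second half of $[0,\sigma^{-0.8}]$, it follows that $1-U\le K\sigma^{0.6}$ on $|x|\le\frac13\sigma^{-0.1}$.

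*Relaxation.* As long as this bound holds, (3.2) shows that the drift of $N_t=\int\operatorname{sech}(\lambda x)(1-U_t)\,dx$ is at most $-2\beta N_t+K\exp(-\frac\lambda3\sigma^{-0.1})$. We stop the process when the bound fails and use Markov's inequality. At time $\sigma^{-0.8}$ we obtain $N_t\le\exp(-c\sigma^{-0.1})$ with probability tending to one. This implies purity on $[-\sigma^{-0.08},\sigma^{-0.08}]$. ∎

*Proof of Proposition 3.3(2).* Put $b_0=2\sigma^{-0.06}$ and $\varepsilon=\sigma^{0.6}$, and assume that the edges of $u_0$ lie in $[-b_0/2,b_0/2]$. By (2.1) and (A.4), at time $1$ we have $y\ge\Phi(\cdot+b_0)-\varepsilon$ on $|x|\le\frac12\sigma^{-2}$. From then on we use the control
$$\psi=2K_3\varepsilon\big(\mathbf 1_{[-3b_0,0]}-\mathbf 1_{[0,3b_0]}\big).$$
Then $|k|\le2K_3\varepsilon$, and $k\ge K_3\varepsilon$ on $[-2b_0,-b_1]$ for a constant $b_1$. Choose $b_2$ such that $3K_3g(\Phi(x))\le\beta$ for $|x|\ge b_2$, and put $b=b_1+b_2$.

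Let $r$ move from $-b_0$ to $-b$ at speed $c\varepsilon$, with $c$ small. By (A.5), the function $\Phi(x-r)-\varepsilon$ is a subsolution of (A.4) with margin $\beta\varepsilon$. The motion ends at a time $t_3\le K\sigma^{-0.66}$, and the cost is at most $K\varepsilon^2b_0t_3\to0$.

The influence of the lateral boundary is at most $K\exp(Kt+|x|-\frac12\sigma^{-2})$. Together with the symmetric supersolution, we obtain
$$\Phi(x+b)-2\varepsilon\le U_{t_3}(x)\le\Phi(x-b)+2\varepsilon,\qquad|x|\le\sigma^{-1}.$$
By (3.1), the expectation of $\int_{|x|>1/\sigma}|U_{t_3}-H_0|$ tends to zero. With probability tending to one, $U_{t_3}$ is therefore within $o(1)$ of $\mathcal C_b$ in $L^2$.

We now switch off the control. We wait for a time in $[t_2,t_2+t_1]$, chosen so that the time remaining until $1/\sigma$ is a multiple of $t_1$. By (A.1) and (A.3) we then have $\operatorname{dist}\le\eta$ with probability tending to one. By Proposition 3.1, the same is true at time $1/\sigma$. ∎

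## References

1. O. Al Hammal, H. Chaté, I. Dornic and M. A. Muñoz (2005), Langevin description of critical phenomena with two symmetric absorbing states. *Phys. Rev. Lett.* **94**, 230601.
2. S. Belhaouari, T. Mountford, R. Sun and G. Valle (2006), Convergence results and sharp estimates for the voter model interfaces. *Electron. J. Probab.* **11**, 768–801.
3. M. van den Bosch, C. H. S. Hamster and H. J. Hupkes (2025), Conditional speed and shape corrections for travelling wave solutions to stochastically perturbed reaction-diffusion systems. arXiv:2502.02164.
4. S. Brassesco, A. De Masi and E. Presutti (1995), Brownian fluctuations of the interface in the D=1 Ginzburg–Landau equation with noise. *Ann. Inst. H. Poincaré Probab. Statist.* **31**, 81–118.
5. J. Cardy and U. Täuber (1998), Field theory of branching and annihilating random walks. *J. Stat. Phys.* **90**, 1–56.
6. J. T. Cox and R. Durrett (1995), Hybrid zones and voter model interfaces. *Bernoulli* **1**, 343–370.
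7. A. Etheridge, R. Forien, T. Hughes and S. Penington (2026), Fluctuations for fully pushed stochastic fronts. arXiv:2604.00128.
8. I. Fatkullin, G. Kovačič and E. Vanden-Eijnden (2010), Reduced dynamics of stochastically perturbed gradient flows. *Commun. Math. Sci.* **8**, 439–461.
9. P. C. Fife and J. B. McLeod (1977), The approach of solutions of nonlinear diffusion equations to travelling front solutions. *Arch. Rational Mech. Anal.* **65**, 335–361.
10. T. Funaki (1995), The scaling limit for a stochastic PDE and the separation of phases. *Probab. Theory Related Fields* **102**, 221–288.
11. Th. Gallay and S. Slijepčević (2001), Energy flow in extended gradient partial differential equations. *J. Dynam. Differential Equations* **13**, 757–789.
12. D. J. Grabiner (1999), Brownian motion in a Weyl chamber, non-colliding particles, and random matrices. *Ann. Inst. H. Poincaré Probab. Statist.* **35**, 177–204.
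13. C. H. S. Hamster and H. J. Hupkes (2019), Travelling waves for reaction-diffusion equations forced by translation invariant noise. arXiv:1906.01844.
14. C. H. S. Hamster and H. J. Hupkes (2020), Stability of travelling waves on exponentially long timescales in stochastic reaction-diffusion equations. arXiv:2003.02044.
15. N. V. Krylov (2007), Maximum principle for SPDEs and its applications. In: *Stochastic Differential Equations: Theory and Applications*, World Scientific, 311–338.
16. R. Manthey and T. Zausinger (1999), Stochastic evolution equations in $L^{2\nu}_\rho$. *Stochastics Stochastics Rep.* **66**, 37–85.
17. S. P. Meyn and R. L. Tweedie (1994), State-dependent criteria for convergence of Markov chains. *Ann. Appl. Probab.* **4**, 149–168.
18. C. Mueller, L. Mytnik and L. Ryzhik (2019), The speed of a random front for stochastic reaction-diffusion equations with strong noise. arXiv:1903.03645.
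19. C. Mueller and R. Tribe (1997), Finite width for a random stationary interface. *Electron. J. Probab.* **2**, no. 7.
20. A. Schindler and D. Blömker (2021), Kink motion for the one-dimensional stochastic Allen–Cahn equation. arXiv:2104.02792.
21. J. M. Swart (2012), Noninvadability implies noncoexistence for a class of cancellative systems. arXiv:1211.7178.
22. R. Tribe and N. Woodward (2011), Stochastic order methods applied to stochastic travelling waves. *Electron. J. Probab.* **16**, 436–469.
23. W. Xu, W. Zhao and S. Zhou (2024), Interface fluctuations for 1D stochastic Allen–Cahn equation revisited. arXiv:2402.19070.
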